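\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\cR}{\mathcal R}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Sred}{\operatorname{Scal}_{\sharp}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
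\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Scalar pinching and Hermitian symmetric spaces]
{Scalar Curvature Pinching and the Extremality of Hermitian Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fubini--Study metric has the best scalar curvature pinching
among all Riemannian metrics on complex projective space.  Every metric with
$\sec\le4$ on $\CP^n$, or on any closed symplectic $2n$-manifold, satisfies
\[
        \min\Scal\le 4n(n+1).
\]
No metric on such a manifold has $n(n-1)$-positive curvature operator, and the
K\"ahler--Einstein metric of every Hermitian symmetric space of compact type is
maximal in the sense of Labbi.  These sharp results follow from an index
obstruction to a curvature condition that is stable under surgery in
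codimension four.  We classify the simply connected manifolds of dimension at
least seven with torsion-free second homology that satisfy this condition.  The
obstruction comes from a spin$^c$ Dirac equation whose connection is determined
by the spinor.
\end{abstract}
\maketitle
\tableofcontents

%============================================================
\section{Introduction}
%============================================================

A basic question in Riemannian geometry is whether the symmetric metric on a
compact symmetric space is the best metric on the underlying smooth manifold.
We consider the form of this question in which scalar curvature is measured
against an upper curvature bound.  Let $(M^m,g)$ be closed and connected, and
let $\cR$ be its curvature operator on $\Lambda^2T^*M$, normalized so that
$\cR=\Id$ on the unit sphere.  Labbi \cite{Labbi} introduced the invariants
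\[
        \Riem(g)=\min_M\frac{\Scal}{2\lambda_{\max}(\cR)},
        \qquad
        \Riem(M)=\sup_g\Riem(g),
\]
where $\Riem(g)=0$ unless $\Scal>0$.  He proposed the study of \emph{maximal
metrics}, those which attain $\Riem(M)$.  One can equally compare $\Scal$ with
the largest sectional curvature.  One can also ask for the least $k$ such that
$M$ has a metric with $k$-positive curvature operator, meaning that the sum of
the $k$ lowest eigenvalues of $\cR$ is everywhere positive.

The first test case is $\CP^n$.  For $n=2$ the Bochner formula on self-dual
forms applies \cite{MicallefWang,Gursky}, and the invariant $\Riem$ of
four-manifolds is the subject of \cite{Four}.  For larger $n$ the available
bounds are far from the Fubini--Study values.  That metric has $\Riem=n$, while
the vanishing theorem for Betti numbers in \cite{Labbi} gives an upper bound of
order $3n^2/2$.  Its curvature operator is $k$-positive only for $k>n(n-1)$,
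while the obstructions of Petersen--Wink \cite{PetersenWink}, Wink \cite{Wink}
and Bettiol--Goodman \cite{BettiolGoodman} concern values of $k$ that grow
linearly with the dimension.  Sharp scalar curvature estimates on $\CP^n$ are
known under an assumption on the size of the metric.  Goette--Semmelmann
\cite{GoetteSemmelmann} compare areas with those of a K\"ahler metric, and
Cecchini--Hirsch--Zeidler \cite{CHZ} use the stable $2$-systole.

In this paper we solve all three problems for $\CP^n$, and Labbi's problem for
every Hermitian symmetric space of compact type.  The competing metrics are
arbitrary.  In particular, they need not be compatible with a complex or
symplectic structure.

\begin{definition}\
\begin{enumerate}[label=(\roman*)]
\item A closed connected oriented manifold $M^{2n}$ is cohomologically
symplectic if there is a class $x\in H^2(M;\RR)$ with $x^n\ne0$.

\item The comass of a two-form $\tau$ at a point is
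$\|\tau\|=\max_{|X|=|Y|=1}\tau(X,Y)$.  The reduced scalar curvature of $(M,g)$
is the continuous function
\[
        \Sred=\Scal-2\max_{\|\tau\|\le1}\inner{\cR\tau}{\tau}.
\]
\end{enumerate}
\end{definition}

Taking $\tau=0$ shows that $\Sred\le\Scal$.  Every closed connected symplectic
manifold is cohomologically symplectic and spin$^c$.

\begin{theorem}\label{thm:pinching}
Let $M^{2n}$, $n\ge2$, be a cohomologically symplectic spin$^c$ manifold, and
let $g$ be any Riemannian metric on $M$.
\begin{enumerate}[label=(\roman*)]
\item If $\sec\le4$, then $\min_M\Scal\le4n(n+1)$.
\item $\Riem(g)\le n$.
\item The curvature operator of $g$ is not $n(n-1)$-positive.
\item Every isometric immersion of $(M,g)$ into a Euclidean space has a point
where $|H|^2\le2|A|^2$.  Here $A$ is the second fundamental form and $H=\tr A$.
\end{enumerate}
Statements (i) and (iii) are sharp on $\CP^n$.  Statements (ii) and (iv) are
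sharp on every Hermitian symmetric space of compact type.
\end{theorem}

All four statements follow from one obstruction.  For a large class of simply
connected manifolds, this obstruction and the $\alpha$-invariant are the only
ones.

\begin{theorem}\label{thm:main}
Let $M^m$ be closed and connected.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $m$ is even and that $M$ has a spin$^c$ structure whose Dirac
operator has nonzero index.  Then every metric on $M$ satisfies
\[
        \inf_{0\ne u\in W^{1,2}}
        \frac{\int_M\bigl(4|du|^2+\Sred u^2\bigr)}{\int_Mu^2}\le0 .
\]
In particular, $M$ has no metric with $\Sred>0$.

\item Suppose that $M$ is simply connected, $m\ge7$, and $H_2(M;\ZZ)$ is
torsion-free.  Then $M$ has a metric with $\Sred>0$ if and only if all its
spin$^c$ Dirac operators have index zero and, when $M$ is spin,
$\alpha(M)=0$ in $KO_m$.  For odd $m$ the index condition is vacuous.
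\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} parallels the classification of simply connected
manifolds of positive scalar curvature, due to Lichnerowicz, Hitchin,
Gromov--Lawson and Stolz \cite{Lichnerowicz,Hitchin,GromovLawson,Stolz92}.
There, surgery is allowed in codimension three and only the untwisted Dirac
operator obstructs.  Here, surgery is allowed in codimension four and the twists
by all line bundles obstruct.
\end{remark}

\begin{remark}
For $n\ge4$, parts (i) and (ii) of Theorem~\ref{thm:pinching} cannot follow from
a vanishing theorem for Betti numbers.  Indeed, every product of unit spheres
$S^p\times S^{2n-p}$ has $\lambda_{\max}(\cR)=1$ and
$\Scal\ge2n(n-1)>n(n+1)$.
\end{remark}

\begin{corollary}\label{cor:variational}
Let $n\ge2$.  Every Hermitian symmetric space $M^{2n}$ of compact type has
\[
        \Riem(M)=n,
\]
and its symmetric K\"ahler--Einstein metric is maximal.  On $\CP^n$,
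\[
        \max\bigl\{\min\Scal_g:\ \sec_g\le4\bigr\}=4n(n+1),
\]
and the least integer $k$ for which some metric has $k$-positive curvature
operator is $n(n-1)+1$.
\end{corollary}

\begin{proof}
These manifolds are K\"ahler, so Theorem~\ref{thm:pinching} applies.  Moreover,
$k$-positivity implies $(k+1)$-positivity.  The stated values are attained by
the models in Section~\ref{sec:models}.
\end{proof}

We do not classify the metrics that attain these values.

\subsection{The coupled Dirac mechanism}

The Lichnerowicz formula for a spin$^c$ Dirac operator contains the curvature
$\Omega$ of an auxiliary line bundle.  The size assumptions in
\cite{GoetteSemmelmann,CHZ} serve to bound this term.  A pinching hypothesis
provides no evident bound on it, so we eliminate the term instead.

Fix $\delta>0$.  We look for a spinor $\psi$ and a real one-form $b$ such that,
for the connection $\nabla^b=\nabla+ib$,
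\begin{equation}\label{eq:system}
        D^b\psi=0,
        \qquad
        \Re\inner{\nabla^b\psi}{i\psi}=-\delta b,
        \qquad
        \int_M|\psi|^2=1 .
\end{equation}
The exterior derivative of the second equation determines the new curvature
$\Omega+db$ algebraically, as a sum of three terms.  The first is quadratic in
$\nabla^b\psi$, and in the Lichnerowicz formula it is absorbed by
$|\nabla^b\psi|^2$.  The second is linear in $\cR$, and it turns $\Scal$ into
$\Sred$.  The third contributes $O(\delta)$, however large $\Omega$ is.

A nonzero index produces a weak solution of \eqref{eq:system}.  We do not need
its regularity, because the Lichnerowicz identity persists for weak solutions.

Coupling the connection to the spinor is the idea of Seiberg--Witten theory
\cite{Witten}.  Different higher-dimensional systems are studied in
\cite{FineGhosh,Ghosh}.  Finite-dimensional approximation combined with a
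theorem of Borsuk--Ulam type was used for the monopole equations by Furuta
\cite{Furuta}.  The second equation in \eqref{eq:system} has the form of the
London equation of superconductivity.  The two identities that we use for its
left-hand side are versions of the Gordon decomposition and of the Mermin--Ho
relation \cite{MerminHo}.

\subsection{Existence from surgery}

The inequality $\Sred>0$ holds on $S^3\times\RR^{m-3}$ and on
$\HP^2\times\RR^{m-8}$.  By Hoelzel's theorem \cite{Hoelzel}, the first fact
gives stability under surgery in codimension four.  The second gives metrics on
$\HP^2$-bundles.  We then follow the strategy of Gromov--Lawson and Stolz, with
bordism over $K(\pi_2(M),2)$ in place of bordism over a point.

\subsection{Organization}
Section~\ref{sec:models} fixes conventions and computes the symmetric models.
Section~\ref{sec:algebra} contains the pointwise inequalities.
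Section~\ref{sec:estimate} solves \eqref{eq:system} and proves
Theorem~\ref{thm:main}(i) and Theorem~\ref{thm:pinching}.
Section~\ref{sec:classification} proves Theorem~\ref{thm:main}(ii).

%============================================================
\section{The standard symmetric models}
\label{sec:models}
%============================================================

Indices refer to an orthonormal frame $e_1,\dots,e_m$, and $R_{jkjk}$ is a
sectional curvature.  The forms $e^j\wedge e^k$, $j<k$, are orthonormal.  Thus
\[
        \inner{\cR\tau}{\tau}=\frac14\sum_{j,k,l,p}R_{jklp}\tau_{jk}\tau_{lp},
        \qquad
        \Scal=2\tr\cR .
\]
We identify $\tau$ with the skew matrix $(\tau_{jk})$, whose operator norm is
$\|\tau\|$.  In dimension $2n$ we have $|\tau|^2\le n\|\tau\|^2$.  The first
Bianchi identity gives
\begin{equation}\label{eq:bianchi}
        \sum_{j,k,l,p}R_{jklp}\tau_{jl}\tau_{kp}=2\inner{\cR\tau}{\tau}.
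\end{equation}
For a Euclidean immersion with shape operators $A_\nu$ in an orthonormal normal
frame, the Gauss equation gives
\begin{equation}\label{eq:gauss}
        \Scal=|H|^2-|A|^2,
        \qquad
        2\inner{\cR\tau}{\tau}=\sum_\nu\inner{A_\nu}{\tau A_\nu\tau^T}.
\end{equation}

\subsection{Hermitian symmetric spaces}

Let $M^{2n}=G/K$ be Hermitian symmetric of compact type, with Cartan
decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$.  Give $\mathfrak g$
the negative of its Killing form.  Then $\Ric=g/2$, so $\Scal=n$.  Also
$\cR=C^*C$, where $C:\Lambda^2\mathfrak p\to\mathfrak k$ is the Lie bracket.
For $Z\in\mathfrak k$,
\[
        |C^*Z|^2=\sum_{j<k}\inner{[Z,e_j]}{e_k}^2
        =\frac12\bigl|\operatorname{ad}Z|_{\mathfrak p}\bigr|^2
        \le\frac12|Z|^2,
\]
with equality when $Z$ is central in $\mathfrak k$.  Hence
$\lambda_{\max}(\cR)=1/2$ and $\Riem(g)=n$.

Let $Z$ be the central element with $\operatorname{ad}Z|_{\mathfrak p}=J$.  Its
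adjoint orbit is an isometric copy of $M$ in $\mathfrak g$, with tangent space
$\mathfrak p$ and normal space $\mathfrak k$ at $Z$.  The isometry
$\operatorname{Ad}\exp(\pi Z/2)$ preserves the orbit, acts as $J$ on
$\mathfrak p$, and fixes $\mathfrak k$.  Therefore $A(JX,JY)=A(X,Y)$, and
\eqref{eq:gauss} gives $2\inner{\cR\omega}{\omega}=|A|^2$ for the K\"ahler form
$\omega$.  On a K\"ahler manifold, \eqref{eq:bianchi} gives
$2\inner{\cR\omega}{\omega}=\Scal$.  Thus $|H|^2=2|A|^2$ everywhere on the orbit.

For $\CP^n$ with $1\le\sec\le4$, we have $\Scal=4n(n+1)$.  The eigenvalues of
$\cR$ are $2n+2$, $2$ and $0$, with multiplicities $1$, $n^2-1$ and $n(n-1)$
\cite{BourguignonKarcher}.  So $\cR$ is $(n(n-1)+1)$-positive.  This proves the
sharpness assertions in Theorem~\ref{thm:pinching}.

\subsection{Two models with positive reduced scalar curvature}

Restriction to a subspace does not increase comass.  Hence a flat factor does
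not change $\Sred$.  On the unit sphere $S^3$ we have $\Scal=6$ and
$|\tau|=\|\tau\|$.  On $\HP^2$ with $1\le\sec\le4$, we have $\Scal=128$ and
$\lambda_{\max}(\cR)=8$ \cite{BourguignonKarcher}, while
$|\tau|^2\le4\|\tau\|^2$.  Consequently,
\begin{equation}\label{eq:positive-models}
        \Sred(S^3\times\RR^{m-3})=4,
        \qquad
        \Sred(\HP^2\times\RR^{m-8})\ge64 .
\end{equation}

%============================================================
\section{The algebra of the reduced scalar curvature}
\label{sec:algebra}
%============================================================

Throughout this section we work at one point of a Riemannian manifold of
dimension $2n$.

\subsection{The curvature estimates}

The first part of the next proposition adapts Berger's averaging of holomorphic
sectional curvature.  When $\tau$ is the fundamental form of an almost Hermitian
structure, $\Scal-2\inner{\cR\tau}{\tau}$ is its Bochner curvature term.
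Chow and Wan \cite{ChowWan} evaluate that term through the Gauss equation, and
their identity implies Theorem~\ref{thm:pinching}(iv) for almost K\"ahler
metrics.  The last part uses the same computation for a general $\tau$.

\begin{proposition}\label{prop:curvature}
Let $n\ge2$.
\begin{enumerate}[label=(\roman*)]
\item If $K\ge0$ and $\sec\le K$, then
$\Sred\ge\frac43\bigl(\Scal-n(n+1)K\bigr)$.
\item If $\lambda_{\max}(\cR)\ge0$, then
$\Sred\ge\Scal-2n\lambda_{\max}(\cR)$.
\item If $\cR$ is $n(n-1)$-positive, then $\Sred>0$.
\item For a Euclidean immersion, $\Sred\ge|H|^2-2|A|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\tau$ with $\|\tau\|\le1$.

(i) The curvature operator $\cR'=K\Id-\cR$ has nonnegative sectional curvature,
and $\Scal'=2n(2n-1)K-\Scal$.  Let $X$ be a standard Gaussian vector.  Its
fourth moments are
$\mathbb E\,X_jX_kX_lX_p=\delta_{jk}\delta_{lp}+\delta_{jl}\delta_{kp}
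+\delta_{jp}\delta_{kl}$.  Together with \eqref{eq:bianchi}, this gives
\[
        0\le\mathbb E\,R'(X,\tau X,X,\tau X)
        =\inner{\Ric'}{\tau^T\tau}+6\inner{\cR'\tau}{\tau}
        \le\Scal'+6\inner{\cR'\tau}{\tau}.
\]
The last step uses $\Ric'\ge0$ and $\tau^T\tau\le\Id$.  Hence
\[
        2\inner{\cR\tau}{\tau}
        \le2nK+\frac13\Scal'
        =\frac13\bigl(4n(n+1)K-\Scal\bigr).
\]

(ii) This follows from $|\tau|^2\le n$.

(iii) Define $T$ on $\Lambda^2$ by $T(X\wedge Y)=\tau X\wedge\tau Y$.  It is
symmetric, its eigenvalues lie in $[-1,1]$, and $\tr T=|\tau|^2\le n$.  By
\eqref{eq:bianchi}, $\tr(\cR T)=\inner{\cR\tau}{\tau}$.  Let $\xi_a$ be an
orthonormal eigenbasis of $\cR$, with eigenvalues
$\lambda_1\le\lambda_2\le\cdots$.  Put
$w_a=\frac12\inner{(\Id-T)\xi_a}{\xi_a}\in[0,1]$.  Then
\[
        \Scal-2\inner{\cR\tau}{\tau}=4\sum_aw_a\lambda_a,
        \qquad
        \sum_aw_a\ge\frac{n(2n-1)-n}{2}=n(n-1)=:k .
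\]
By hypothesis $\lambda_1+\dots+\lambda_k>0$, so $\lambda_k>0$.  The claim follows
from
\[
        \sum_aw_a\lambda_a-\sum_{a\le k}\lambda_a
        =\sum_{a\le k}(w_a-1)\lambda_a+\sum_{a>k}w_a\lambda_a
        \ge\lambda_k\Bigl(\sum_aw_a-k\Bigr)\ge0 .
\]

(iv) Apply \eqref{eq:gauss} and $|\tau A_\nu\tau^T|\le|A_\nu|$.
\end{proof}

\subsection{The spinor estimate}

Let $S$ be the complex spinor space.  Clifford multiplication is
skew-Hermitian and satisfies $e_je_k+e_ke_j=-2\delta_{jk}$.  From now on,
$\inner{\cdot}{\cdot}$ denotes the \emph{real part} of the Hermitian product.
For $\psi\in S$ and $\Phi=(\Phi_j)\in T^*M\otimes S$, define
\[
        \rho=|\psi|^2,
        \qquad
        \sigma_{jk}=\inner{ie_je_k\psi}{\psi},
        \qquad
        B(\Phi)_{jk}=2\inner{i\Phi_j}{\Phi_k}.
\]
Both $\sigma=\sigma(\psi)$ and $B(\Phi)$ are real two-forms.  They satisfy
\begin{equation}\label{eq:wirtinger}
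        \|\sigma\|\le\rho,
        \qquad
        |\inner{B(\Phi)}{\tau}|
        =\Bigl|\sum_{j,k}\tau_{jk}\inner{i\Phi_j}{\Phi_k}\Bigr|
        \le\|\tau\|\,|\Phi|^2 .
\end{equation}
For $\delta>0$, set
\[
        E_\delta(\psi,\Phi)=|\Phi|^2-\frac{\inner{B(\Phi)}{\sigma}}{\rho+\delta}.
\]

\begin{lemma}\label{lem:gradient}
We have $0\le E_\delta\le2|\Phi|^2$.  If $\psi\ne0$, then
\[
        E_\delta\ge\frac1\rho
        \bigl(|\inner{\Phi}{\psi}|-|\inner{\Phi}{i\psi}|\bigr)^2 .
\]
\end{lemma}

\begin{proof}
The form $\tau=\sigma/(\rho+\delta)$ has comass at most one, so the first claim
follows from \eqref{eq:wirtinger}.  For the second, write
$\Phi=(a+ic)\otimes\psi/|\psi|+\Xi$.  Here $a,c$ are real one-forms and each
$\Xi_j$ is orthogonal to $\CC\psi$.  Then $B(\Phi)=2a\wedge c+B(\Xi)$.
Applying \eqref{eq:wirtinger} to $\Xi$, we obtain
\[
        E_\delta\ge|a|^2+|c|^2-2\tau(a,c)\ge(|a|-|c|)^2 .\qedhere
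\]
\end{proof}

Given a real two-form $\Omega$, define
\begin{equation}\label{eq:Q}
        Q_\delta(\psi,\Phi)
        =E_\delta(\psi,\Phi)+\frac14\Scal\rho
        -\frac{\inner{\cR\sigma}{\sigma}}{2(\rho+\delta)}
        +\frac{\delta\inner{\Omega}{\sigma}}{\rho+\delta}.
\end{equation}

\begin{proposition}\label{prop:Q}
There is a constant $C$, depending only on $n$ and on bounds for $\cR$ and
$\Omega$, such that $|Q_\delta|\le2|\Phi|^2+C\rho$.  Moreover,
\[
        Q_\delta\ge E_\delta+\frac14\Sred\rho-\delta\sqrt n\,|\Omega| .
\]
\end{proposition}

\begin{proof}
Since $|\sigma|\le\sqrt n\,\rho$, the first claim follows from
Lemma~\ref{lem:gradient}.  The same bound shows that the last term in
\eqref{eq:Q} is at least $-\delta\sqrt n\,|\Omega|$.  Finally,
$\|\sigma\|\le\rho$ and $\Scal-\Sred\ge0$ give
\[
        \frac{\inner{\cR\sigma}{\sigma}}{2(\rho+\delta)}
        \le\frac{(\Scal-\Sred)\rho^2}{4(\rho+\delta)}
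        \le\frac14(\Scal-\Sred)\rho .\qedhere
\]
\end{proof}

%============================================================
\section{Proof of the estimates in Theorems \ref{thm:pinching} and \ref{thm:main}}
\label{sec:estimate}
%============================================================

Let $(M^{2n},g)$ be closed and connected.  Fix a spin$^c$ structure with spinor
bundle $S=S^+\oplus S^-$, a smooth spin$^c$ connection $\nabla$, and the
associated Dirac operator $D$.  There is a real two-form $\Omega$ such that the
curvature of $\nabla$ is
\begin{equation}\label{eq:spin-curvature}
        R^\nabla_{jk}=-\frac12\sum_{l<p}R_{jklp}e_le_p+i\Omega_{jk}.
\end{equation}
We use this $\Omega$ in \eqref{eq:Q}.  For a smooth real one-form $b$, the
connection $\nabla^b=\nabla+ib$ satisfies \eqref{eq:spin-curvature} with
$\Omega+db$ in place of $\Omega$.  Its Dirac operator is
$D^b\psi=D\psi+ib\cdot\psi$.  The Lichnerowicz formula
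\cite[Appendix D]{LawsonMichelsohn} reads
\begin{equation}\label{eq:lichnerowicz}
        \int_M|D^b\psi|^2
        =\int_M\Bigl(|\nabla^b\psi|^2+\frac14\Scal\rho
        +\inner{\Omega+db}{\sigma}\Bigr).
\end{equation}

\subsection{The current and the integral identity}

\begin{lemma}\label{lem:current}
Let $\psi$ and $b$ be smooth, and set $\mathcal J=\inner{\nabla^b\psi}{i\psi}$.
Then
\begin{equation}\label{eq:curl}
        d\mathcal J=\rho(\Omega+db)+\frac12\cR\sigma+B(\nabla^b\psi).
\end{equation}
If $D^b\psi=0$, then also
\begin{equation}\label{eq:gordon}
        d^*\sigma=-2\mathcal J .
\end{equation}
\end{lemma}

\begin{proof}
Use a frame that is parallel at the given point.  Differentiation gives
\[
        (d\mathcal J)_{jk}
        =\inner{R^{\nabla^b}_{jk}\psi}{i\psi}
        +2\inner{i\nabla^b_j\psi}{\nabla^b_k\psi}.
\]
Since $\inner{e_le_p\psi}{i\psi}=-\sigma_{lp}$, this is \eqref{eq:curl}.

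For $j\ne k$ the operator $ie_je_k$ is Hermitian.  If $D^b\psi=0$, then
$\sum_{j\ne k}e_j\nabla^b_j\psi=-e_k\nabla^b_k\psi$.  Hence
\[
        (d^*\sigma)_k=-\sum_j\nabla_j\sigma_{jk}
        =2\sum_{j\ne k}\inner{ie_ke_j\nabla^b_j\psi}{\psi}
        =2\inner{i\nabla^b_k\psi}{\psi}=-2\mathcal J_k .\qedhere
\]
\end{proof}

Fix $\delta>0$.  The second equation in \eqref{eq:system} is linear in $b$ and
has a unique solution at each point.  Accordingly, for $\psi\in W^{1,1}(S)$ we
set
\begin{equation}\label{eq:nonlinear-derivative}
        b_\psi=-\frac{\inner{\nabla\psi}{i\psi}}{\rho+\delta},
        \qquad
        \hn\psi=\nabla\psi+ib_\psi\otimes\psi,
        \qquad
        \widehat D\psi=\sum_je_j\hn_j\psi .
\end{equation}
Thus $\hn\psi$ is obtained from $\nabla\psi$ by multiplying the component along
$\RR i\psi$ by $\delta/(\rho+\delta)$.  In particular,
\begin{equation}\label{eq:components}
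        |\hn\psi|\le|\nabla\psi|,
        \qquad
        \inner{\hn\psi}{\psi}=|\psi|\,d|\psi|,
        \qquad
        \inner{\hn\psi}{i\psi}=-\delta b_\psi .
\end{equation}

\begin{proposition}\label{prop:identity}
Let $\psi\in W^{1,1}\cap L^2$, and suppose that $\hn\psi$ and $b_\psi$ belong to
$L^2$.  Then
\begin{equation}\label{eq:identity}
        \int_M|\widehat D\psi|^2=\int_MQ_\delta(\psi,\hn\psi).
\end{equation}
\end{proposition}

\begin{proof}
Put $b=b_\psi$.  Suppose first that $\psi$ is smooth.  Then $b$ is smooth and
$\mathcal J=-\delta b$, so \eqref{eq:curl} becomes
\[
        (\rho+\delta)(\Omega+db)=\delta\Omega-\frac12\cR\sigma-B(\hn\psi).
\]
Substitution in \eqref{eq:lichnerowicz} gives \eqref{eq:identity}.

Next let $\psi\in W^{1,2}$.  Choose smooth $\psi_k\to\psi$ in $W^{1,2}$.  After
passing to a subsequence, $\psi_k$ and $\nabla\psi_k$ converge almost everywhere
and are dominated by a fixed $L^2$ function.  Both integrands in
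\eqref{eq:identity} are continuous functions of $(\psi,\nabla\psi)$.  By
\eqref{eq:components} and Proposition~\ref{prop:Q}, both are bounded by a
multiple of $|\nabla\psi|^2+|\psi|^2$.  Dominated convergence gives
\eqref{eq:identity}.

In the general case, take $T\ge1$ and truncate:
\[
        \psi_T=\chi\psi,
        \qquad
        \chi=\frac{T}{\max\{T,|\psi|\}} .
\]
Then $\psi_T\in W^{1,1}\cap L^\infty$, and $\nabla\psi_T=\nabla\psi$ almost
everywhere on $\{|\psi|\le T\}$.  On $\{|\psi|>T\}$, write
\[
        \nabla\psi=(d|\psi|+i\theta)\otimes\frac{\psi}{|\psi|}+\Xi,
        \qquad
        \theta=-\frac{\rho+\delta}{|\psi|}\,b,
\]
with $\Xi$ orthogonal to $\CC\psi$.  Note that $|\Xi|\le|\hn\psi|$.  On this set,
\[
        \nabla\psi_T=\chi\Bigl(i\theta\otimes\frac{\psi}{|\psi|}+\Xi\Bigr),
        \qquad
        \chi|\theta|=T\,\frac{\rho+\delta}{\rho}\,|b|
        \le\frac{T^2+\delta}{T}\,|b| .
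\]
Hence $\psi_T\in W^{1,2}$, and \eqref{eq:identity} holds for $\psi_T$.  Passing
from $\nabla\psi_T$ to $\hn\psi_T$ multiplies the $\theta$-term by
$\delta/(T^2+\delta)$.  Therefore, almost everywhere on $M$,
\[
        |\hn\psi_T|\le|\hn\psi|+\delta|b|,
        \qquad
        |\psi_T|\le|\psi| .
\]
Let $T\to\infty$ through the integers and apply dominated convergence again.
\end{proof}

\subsection{Weak solutions of the coupled equation}

Assume now that $D:\Gamma(S^+)\to\Gamma(S^-)$ has nonzero index.  After
interchanging the names of $S^+$ and $S^-$ if necessary, the index is positive.
Set
\[
        C_0=\max_M\Bigl(\frac14|\Scal|+\sqrt n\,|\Omega|\Bigr).
\]

\begin{lemma}\label{lem:galerkin}
Let $V$ be a finite-dimensional space of smooth real one-forms, with
$L^2$-projection $P_V$.  There are $b\in V$ and a smooth $\psi\in\Gamma(S^+)$
with $\|\psi\|_{L^2}=1$ such that
\[
        D^b\psi=0,
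        \qquad
        P_V\inner{\nabla^b\psi}{i\psi}=-\delta b,
        \qquad
        \int_M\bigl(|\nabla^b\psi|^2+2\delta|b|^2\bigr)\le C_0 .
\]
\end{lemma}

\begin{proof}
Let $v_a$ be an $L^2$-orthonormal basis of $V$.  For $\psi\in L^2$, put
\[
        \beta(\psi)=\frac1{2\delta}\sum_a
        \Bigl(\int_M\inner{\sigma(\psi)}{dv_a}\Bigr)v_a .
\]
The map $\beta:L^2\to V$ is continuous, even, and bounded on the unit sphere.

Let $F^\pm_\Lambda\subset\Gamma(S^\pm)$ be the sum of the eigenspaces of $D^2$
with eigenvalue at most $\Lambda\ge0$.  Let $\Pi_\Lambda$ be the projection onto
$F^-_\Lambda$.  Then $DF^+_\Lambda\subset F^-_\Lambda$, and
$\dim F^+_\Lambda-\dim F^-_\Lambda$ is the index.  The map
\[
        \psi\longmapsto D\psi+\Pi_\Lambda\bigl(i\beta(\psi)\cdot\psi\bigr)
\]
is odd and continuous.  It sends the unit sphere of $F^+_\Lambda$ into the
lower-dimensional space $F^-_\Lambda$.  By the Borsuk--Ulam theorem it has a
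zero $\psi_\Lambda$.

The norms $\|D\psi_\Lambda\|_{L^2}$ are bounded independently of $\Lambda$.  By
the elliptic estimate, along some sequence $\Lambda\to\infty$ the spinors
$\psi_\Lambda$ converge weakly in $W^{1,2}$ and strongly in $L^2$.  The limit
$\psi$ has unit norm and satisfies $D^b\psi=0$ with $b=\beta(\psi)$.  Since $b$
is smooth, so is $\psi$.

Now $2\delta b=P_Vd^*\sigma$.  The second equation therefore follows from
\eqref{eq:gordon}.  Moreover,
$\int_M\inner{db}{\sigma}=2\delta\int_M|b|^2$, so \eqref{eq:lichnerowicz} gives
the energy bound.
\end{proof}

\begin{proposition}\label{prop:weak}
For every $\delta>0$ there is $\psi\in W^{1,1}(S^+)$ with $\|\psi\|_{L^2}=1$
such that
\begin{equation}\label{eq:weak}
        \widehat D\psi=0,
        \qquad
        \int_M\bigl(|\hn\psi|^2+2\delta|b_\psi|^2\bigr)\le C_0 .
\end{equation}
\end{proposition}

\begin{proof}
Choose spaces $V_1\subset V_2\subset\cdots$ whose union is uniformly dense in
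the continuous one-forms.  Let $(b_k,\psi_k)$ be given by
Lemma~\ref{lem:galerkin} for $V_k$, and put $\Phi^k=\nabla^{b_k}\psi_k$.  Both
$b_k$ and $\Phi^k$ are bounded in $L^2$.  By Kato's inequality, $|\psi_k|$ is
bounded in $W^{1,2}$, and hence in $L^q$ for some finite $q>2$.  Thus
\[
        \nabla\psi_k=\Phi^k-ib_k\otimes\psi_k
\]
is bounded in $L^p$, where $1/p=1/2+1/q<1$.

Pass to a subsequence such that $\psi_k\to\psi$ weakly in $W^{1,p}$ and strongly
in $L^p$, while $b_k\to b$ and $\Phi^k\to\Phi$ weakly in $L^2$.  Interpolation
with the $L^q$ bound shows that $\psi_k\to\psi$ strongly in $L^2$.  In
particular, $\|\psi\|_{L^2}=1$.  It also follows that $b_k\otimes\psi_k$ and
$\inner{\Phi^k}{i\psi_k}$ converge weakly in $L^1$ to $b\otimes\psi$ and
$\inner{\Phi}{i\psi}$.  Therefore
\[
        \Phi=\nabla\psi+ib\otimes\psi,
        \qquad
        \sum_je_j\Phi_j=0 .
\]
The $L^1$ form $\inner{\Phi}{i\psi}+\delta b$ is orthogonal to every $V_k$, so it
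vanishes.  This says that $b=b_\psi$ and $\Phi=\hn\psi$.  The energy bound
follows from weak lower semicontinuity.
\end{proof}

\subsection{Removing the coupling parameter}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $\psi_\delta$ be given by Proposition~\ref{prop:weak}.  Write
$u_\delta=|\psi_\delta|$, $b_\delta=b_{\psi_\delta}$, and
$E_\delta=E_\delta(\psi_\delta,\hn\psi_\delta)$.  By
Propositions~\ref{prop:identity} and \ref{prop:Q},
\begin{equation}\label{eq:almost}
        \int_M\Bigl(E_\delta+\frac14\Sred u_\delta^2\Bigr)
        \le\delta\sqrt n\int_M|\Omega| .
\end{equation}
By \eqref{eq:components} and \eqref{eq:weak}, $u_\delta$ is bounded in $W^{1,2}$
independently of $\delta$.  Along a sequence $\delta\to0$ it converges, weakly
in $W^{1,2}$ and strongly in $L^2$, to a function $u\ge0$ with
$\|u\|_{L^2}=1$.

Fix $\varepsilon>0$.  On $\{u_\delta>\varepsilon\}$, Lemma~\ref{lem:gradient}
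and \eqref{eq:components} give
$|du_\delta|\le E_\delta^{1/2}+\delta|b_\delta|/\varepsilon$.  Hence, by
\eqref{eq:weak},
\[
        \|d(u_\delta-\varepsilon)_+\|_{L^2}
        \le\Bigl(\int_ME_\delta\Bigr)^{1/2}
        +\frac1\varepsilon\sqrt{\frac{C_0\delta}{2}} .
\]
Let $\delta\to0$.  Lower semicontinuity and \eqref{eq:almost} yield
\[
        \int_M|d(u-\varepsilon)_+|^2\le-\frac14\int_M\Sred u^2 .
\]
Letting $\varepsilon\to0$, we obtain $\int_M(4|du|^2+\Sred u^2)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinching}]
Rational classes are dense in $H^2(M;\RR)$, so there is an integral class $x$
with $\int_Mx^n\ne0$.  Take a spin$^c$ structure with determinant class $c$, and
twist it by a line bundle with first Chern class $kx$.  By the Atiyah--Singer
theorem, the index is
\[
        \int_M\widehat A(M)\,e^{c/2+kx}
        =\frac{k^n}{n!}\int_Mx^n+O(k^{n-1}).
\]
This is nonzero for large $k$.  By Theorem~\ref{thm:main}(i), there is a point
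where $\Sred\le0$.  Applying Proposition~\ref{prop:curvature} at that point
proves (i)--(iv); in (ii) we may assume $\Scal>0$, so that
$\lambda_{\max}(\cR)>0$.  Sharpness was shown in Section~\ref{sec:models}.
\end{proof}

%============================================================
\section{Proof of the classification in Theorem \ref{thm:main}}
\label{sec:classification}
%============================================================

If $\Sred>0$, then all spin$^c$ indices vanish by Theorem~\ref{thm:main}(i).
Also $\Scal>0$, so $\alpha(M)=0$ in the spin case \cite{Hitchin}.  For the rest
of this section, assume that $M$ is as in Theorem~\ref{thm:main}(ii) and that
these invariants vanish.

Let $r=b_2(M)$ and $X=(\CP^\infty)^r$.  A basis of $H^2(M;\ZZ)$ defines a map
$f:M\to X$ that is an isomorphism on $\pi_2$.  If $M$ is spin, let $L$ be the
zero bundle on $X$ and put $d=0$.  Otherwise, choose the basis so that its first
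element reduces to $w_2(M)$.  In that case let $L$ be the hyperplane bundle of
the first factor, and put $d=2$.  In both cases $TM\oplus f^*L$ is spin.

Let $\Omega_m(X;L)$ be the bordism group of maps $h:N^m\to X$ from closed
manifolds with a spin structure on $TN\oplus h^*L$.  Let $Y$ be the Thom space of
$L$.  Thus $Y=X_+$ if $d=0$, and
$Y\simeq\CP^\infty\wedge((\CP^\infty)^{r-1})_+$ if $d=2$.  Transversality to the
zero section gives an isomorphism
\begin{equation}\label{eq:thom}
        \widetilde\Omega^{\Spin}_{m+d}(Y)\cong\Omega_m(X;L).
\end{equation}
We use it to regard $[M]$ as an element of $\Omega^{\Spin}_{m+d}(Y)$.  We write
$\alpha:\Omega^{\Spin}_*(Y)\to ko_*(Y)$ for the Atiyah--Bott--Shapiro map to
connective real $K$-homology.

\subsection{The bordism class}

\begin{lemma}\label{lem:ko}
We have $\alpha[M]=0$ in $ko_{m+d}(Y)$.
\end{lemma}

\begin{proof}
We first show that $\alpha[M]$ is torsion.  Rationally, $\alpha$ sends a map
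$h:N\to Y$ to $h_*(\widehat A(N)\cap[N])$.  By the Thom isomorphism, it suffices
to show that
\begin{equation}\label{eq:numbers}
        \int_M\widehat A(M)\,\widehat A(f^*L)\,P=0
\end{equation}
for every polynomial $P$ in classes of degree two.  Let $c=c_1(f^*L)$.  The
polynomial $x\mapsto\int_M\widehat A(M)e^{c/2+x}$ vanishes on $H^2(M;\ZZ)$, by
the index hypothesis if $m$ is even and for degree reasons if $m$ is odd.  Hence
it vanishes on $H^2(M;\RR)$.  Translating by $-c/2$ and differentiating at zero
gives $\int_M\widehat A(M)P=0$ for all $P$.  Since $\widehat A(f^*L)$ is a
polynomial in $c$, this proves \eqref{eq:numbers}.

Next let $Z$ be a pointed complex of finite type with cells only in even
dimensions.  We claim that $\widetilde{ko}_*(\CP^\infty\wedge Z)$ is
torsion-free.  The operation $Sq^2$ joins the two cells of
$\CP^{2k}/\CP^{2k-2}$, so this quotient is stably $\Sigma^{4k-4}\CP^2$.  By
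Wood's equivalence $ko\wedge\CP^2\simeq\Sigma^2ku$, the groups
$\widetilde{ko}_*((\CP^{2k}/\CP^{2k-2})\wedge Z)$ are free and lie in even
degrees.  By induction, the long exact sequences break into short exact ones,
and $\widetilde{ko}_*(\CP^{2k}\wedge Z)$ has the same properties.  The claim
follows on taking the direct limit.

If $d=2$, the claim shows that $\widetilde{ko}_*(Y)$ is torsion-free, and we are
done.  If $d=0$, then $\widetilde{ko}_m(Y)=ko_m\oplus\widetilde{ko}_m(X)$.  The
first component of $\alpha[M]$ is $\alpha(M)=0$.  The second summand is
torsion-free, because $X$ is stably a wedge of smash powers of $\CP^\infty$.
\end{proof}

By an $\HP^2$-bundle we mean one with structure group $\mathrm{PSp}(3)$.  Let
$T_*(Y)\subset\Omega^{\Spin}_*(Y)$ be the subgroup represented by compositions
$P\to N\to Y$, where $P\to N$ is an $\HP^2$-bundle over a closed spin manifold.
We use the following result.

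\begin{theorem}[Stolz, Kreck--Stolz \cite{Stolz92,KreckStolz,Stolz94}]
\label{thm:stolz}
The kernel of $\alpha:\Omega^{\Spin}_*\to ko_*$ is $T_*(\mathrm{pt})$.  For every
CW complex $Y$, the kernel of $\alpha:\Omega^{\Spin}_*(Y)\to ko_*(Y)$ agrees with
$T_*(Y)$ after localization at the prime $2$.
\end{theorem}

\begin{proposition}\label{prop:bundle}
The class $[M]\in\Omega_m(X;L)$ is represented by the total space of an
$\HP^2$-bundle over a closed manifold, possibly empty.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ko} and Theorem~\ref{thm:stolz}, an odd multiple of $[M]$ lies
in $T_*(Y)$.

Now invert $2$.  The coefficient rings $\Omega^{\Spin}_*[\frac12]$ and
$ko_*[\frac12]$ lie in even degrees, as do the cells of $Y$.  Both
Atiyah--Hirzebruch spectral sequences therefore collapse.  Choose bordism
classes $y_a$ that lift a homogeneous basis of $H_*(Y;\ZZ[\frac12])$.  They form
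a basis of $\Omega^{\Spin}_*(Y)[\frac12]$ over $\Omega^{\Spin}_*[\frac12]$, and
their images form a basis of $ko_*(Y)[\frac12]$ over $ko_*[\frac12]$.  Write
$[M]=\sum_ac_ay_a$.  Then $\alpha(c_a)=0$ for every $a$, so
$c_a\in T_*(\mathrm{pt})[\frac12]$.  The product of an $\HP^2$-bundle with a
manifold is again an $\HP^2$-bundle.  Hence $2^s[M]\in T_*(Y)$ for some $s$.

It follows that $[M]\in T_*(Y)$.  Represent it by $P\to N\to Y$, and make the
map $N\to Y$ transverse to the zero section.  Under \eqref{eq:thom}, the class is
represented by the restriction of $P$ to the preimage of the zero section.
\end{proof}

\subsection{Construction of the metric}

\begin{lemma}\label{lem:geometry}
The existence of a metric with $\Sred>0$ is preserved by surgeries of
codimension at least four.  The total space of an $\HP^2$-bundle over a closed
manifold has such a metric.
\end{lemma}

\begin{proof}
As a function of the curvature tensor, $\Sred$ is a minimum of linear
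functions over a compact set.  Thus $\{\Sred>0\}$ is an open convex
$\mathrm O(m)$-invariant cone.  Hoelzel's theorem \cite[Theorem A]{Hoelzel}
states that if such a cone contains the curvature tensor of
$S^{q-1}\times\RR^{m-q+1}$, where $3\le q\le m$, then the corresponding
condition is stable under surgeries of codimension at least $q$.  By
\eqref{eq:positive-models}, we may take $q=4$.

On an $\HP^2$-bundle, take a connection metric with totally geodesic standard
fibers, and scale lengths in the fibers by $t$.  By O'Neill's formulas, in
adapted orthonormal frames $t^2\cR$ converges uniformly, as $t\to0$, to the
curvature operator of $\HP^2\times\RR^{m-8}$.  By \eqref{eq:positive-models},
$\Sred>0$ for small $t$.
\end{proof}

\begin{proof}[Completion of proof of Theorem \ref{thm:main}]
By Proposition~\ref{prop:bundle} and Lemma~\ref{lem:geometry}, there is an
$(X;L)$-bordism $W^{m+1}$ from a manifold $N$ with $\Sred>0$ to $M$.  After adding
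a round sphere to $N$, we may assume that $N$ is nonempty.

The bordism structure defines a map $W\to\mathcal B=B\Spin\times X$, and the
stable tangent bundle of $W$ is pulled back from $\mathcal B$.  Since
$\dim W\ge8$, surgery below the middle dimension in the interior of $W$ makes
this map $4$-connected \cite{Kreck}.  We have
$\pi_1(\mathcal B)=\pi_3(\mathcal B)=0$, and $M\to\mathcal B$ is an isomorphism
on $\pi_2$.  Hence $W$ is simply connected, $\pi_2(M)\to\pi_2(W)$ is an
isomorphism, and $\pi_3(W)=0$.  Thus the pair $(W,M)$ is $3$-connected.

By Wall's theorem \cite{Wall}, if a bordism pair $(W,M)$ is $k$-connected and
$k\le\dim W-4$, then $W$ is built on $M$ from handles of index greater than $k$.
Apply this with $k=3$ and turn the decomposition upside down.  Then $W$ is built
on $N$ from handles of index at most $m-3$.  A handle of index zero adds a round
sphere.  A handle of index $j$, with $1\le j\le m-3$, performs a surgery of
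codimension $m-j+1\ge4$.  By Lemma~\ref{lem:geometry}, $M$ has a metric with
$\Sred>0$.
\end{proof}

\end{document}
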